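\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{{\bf C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\ii}{\sqrt{-1}\,}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\bproof}{\noindent{\it Proof: }}
\newcommand{\eproof}{\ q.~e.~d. \vspace{0.2in}}

\begin{document}

\title{Hermitian Structures of Zero Holomorphic\\ Sectional Curvature associated to $\Spin(7,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: Let $X$ be a compact quotient of the seven-dimensional complex sphere by a lattice in $\Spin(7,1)$. We construct a balanced Hermitian metric on $X$ whose Chern holomorphic sectional curvature is identically zero and whose Chern curvature is nowhere zero. Taking products with tori, we disprove the constant holomorphic sectional curvature conjecture in every complex dimension $n\geq 7$. The examples satisfy the stronger identity $R(v,\bar v)v=0$. We determine the universal cover of every compact balanced manifold with this property. It is a product of a complex Lie group and copies of the complex seven-sphere.

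\

\noindent Keywords: Chern connection, holomorphic sectional curvature, balanced metric, octonions, holonomy.

\

\noindent AMS Subject Classification: Primary 53C55. Secondary 53C29, 53C30, 22E40.

\section{Introduction}

The curvature tensor of a K\"ahler metric is determined by its holomorphic sectional curvature. For a general Hermitian metric, the curvature $R$ of the Chern connection has fewer symmetries, and the function
\[
H(v)=R(v,\bar v,v,\bar v)/|v|^4
\]
sees only one of its components. The following long-standing conjecture predicts that compactness makes up for this loss (see \cite{LZ} \cite{CL}).

\medskip
\noindent{\bf Conjecture.} {\it Let $(M,g)$ be a compact Hermitian manifold on which $H$ is a constant $c$. If $c\neq0$, then $g$ is K\"ahler. If $c=0$, then $g$ is Chern flat, that is, $R=0$.}
\medskip

For surfaces it was proved by Balas and Gauduchon \cite{BG} when $c\leq0$, and by Apostolov, Davidov and Mu\v skarov \cite{ADM} in general. In higher dimensions it has been confirmed for twistor spaces \cite{DGM}, for locally conformally K\"ahler metrics with $c\leq 0$ \cite{CCN} and for complex nilmanifolds \cite{LZ}, among other classes. Recently Chen and Li \cite{CL} proved it for balanced threefolds with $c\leq0$. They record that the balanced case in arbitrary dimension is open. Here a metric is {\it balanced} if its fundamental form satisfies $d\omega^{n-1}=0$. In this article we show that the conjecture is false, even for balanced metrics.

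Our construction has a parallel in the work of Grantcharov, Pedersen and Poon on Heisenberg groups \cite[Section 2.2]{GPP}. They use three anticommuting complex structures to define an invariant geometry on the real group $H_{4m+1}\times\bR^3$, and then identify this geometry with the standard model ${\bf H}^{m+1}$. The compact quotients thus carry both the torsion-free connection of the model and the invariant tensors of the real group. These tensors need not be parallel, but the invariant coframe has skew-symmetric derivative: $\nabla\theta=\frac12d\theta$. Holomorphic sectional curvature is a symmetrized quantity, so it cannot detect a defect of this kind.

A similar situation arises with seven anticommuting complex structures. The standard model is now the complex sphere
\[
Q=\{z\in\bC^8: z_0^2+\dots+z_7^2=1\},
\]
and the real group is the image $L\subset\SO(8,\bC)$ of a half-spin representation of the connected group $\Spin(7,1)$. The transitive proper action of $L$ on $Q$, and the resulting compact quotients, were found by Kobayashi and Yoshino \cite{KY}. Our contribution concerns their Hermitian geometry.

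In Section 2 we write an $L$-invariant Hermitian metric $g_Q$ on $Q$ as a signed sum of squares of holomorphic 1-forms with skew-symmetric derivative. Its curvature is computed in Section 3.

\begin{theorem}\label{theorem1}
Let $\Gamma$ be a torsion-free cocompact lattice in $L$. Then $X=\Gamma\backslash Q$ is a compact complex manifold of dimension seven. The metric induced by $g_Q$ has $H=0$, and its Chern curvature is nonzero at every point. It is balanced and not K\"ahler, and all its Chern--Ricci tensors vanish.
\end{theorem}

The conjecture cannot be repaired by allowing a change of metric or of complex structure.

\begin{theorem}\label{theorem2}
For every $n\geq7$ there is a compact balanced manifold of complex dimension $n$ with $H=0$ which is not homotopy equivalent to any compact Chern flat manifold.
\end{theorem}

The equation $H=0$ says that $R(v,\bar v)v$ is orthogonal to $v$. In our examples this vector is zero. It is natural to ask which other counterexamples arise in this way. We answer this for balanced metrics by a holonomy argument in Sections 4 and 5.

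\begin{theorem}\label{theorem3}
Let $(M,g)$ be a compact connected balanced manifold such that $R(v,\bar v)v=0$ for all $(1,0)$-vectors $v$. Then its universal cover is holomorphically isometric to a product
\[
G\times(Q,c_1g_Q)\times\dots\times(Q,c_rg_Q),\qquad r\geq0,\quad c_\alpha>0,
\]
where $G$ is a complex Lie group with a left-invariant Hermitian metric. In particular, $g$ is Chern flat if $\dim_{\bC}M\leq6$.
\end{theorem}

This extends Boothby's description of compact Chern flat manifolds \cite{Boothby}. It is a Hermitian counterpart of the theorem of Cartan and Schouten \cite{CS}, in which the round seven-sphere appears beside the Lie groups. The proof uses the skew-torsion holonomy theorem of Olmos and Reggiani \cite{OR} and Nagy \cite{Nagy}. A related splitting of Chern holonomy, for parallel torsion and curvature, is due to Ni and Zheng \cite{NZ}.

\section{Basic Constructions}

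\subsection{The spin group and the complex sphere}\label{group}

We first recall the action in \cite{KY}, with proofs. Let $\langle\cdot,\cdot\rangle$ be the Euclidean product on $\bR^8$, extended complex bilinearly to $\bC^8$. Left multiplications by the seven imaginary units of the octonions are real skew-symmetric matrices $I_1,\dots,I_7$ with
\begin{equation}\label{clifford}
I_aI_b+I_bI_a=-2\delta_{ab}.
\end{equation}
For $x\in\bR^7$ put $I_x=\sum x_aI_a$. If $s$ lies in the real unit sphere $S^7$, then $s,I_1s,\dots,I_7s$ is an orthonormal basis. So $x\mapsto I_xs$ is an isometry from $\bR^7$ onto $s^\perp$.

A product of one, two, three or four distinct $I_a$ anticommutes with some $I_c$, and so has trace zero. Hence the 28 skew-symmetric matrices $I_a$ and $I_aI_b$, $a<b$, form an orthogonal basis of $\lie{so}(8)$. Define
\[
\lie m=\mbox{span}_{\bR}\{I_a\},\qquad \lie k=\mbox{span}_{\bR}\{I_aI_b: a<b\},\qquad \lie l=\lie k\oplus\ii\lie m .
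\]
By (\ref{clifford}), $\lie l$ is a real form of $\lie{so}(8,\bC)$. It is the usual spin model of $\lie{so}(7,1)$. Let $K\subset L\subset\SO(8,\bC)$ be the connected subgroups with Lie algebras $\lie k$ and $\lie l$. Elements of $\lie k$ are skew-Hermitian and those of $\ii\lie m$ are Hermitian. Thus $K$ is compact, and $L=\exp(\ii\lie m)K$ is the Cartan decomposition.

\begin{lemma}\label{transitive}
The group $L$ acts transitively on $Q$ with compact stabilizers, and $Q$ is diffeomorphic to $\bR^7\times S^7$.
\end{lemma}
\bproof
Let $s\in S^7$, and let $x,y\in\bR^7$ be orthonormal. The vector $I_yI_xs$ is orthogonal to $s$ and to $I_ys$. It therefore equals $I_us$ for some $u\perp y$. Then $I_xs=-I_yI_us\in\lie k s$. So all orbits of $K$ in $S^7$ are open, and $K$ is transitive on $S^7$.

For real vectors $u$ and $w$, the point $u+\ii w$ lies in $Q$ exactly when $|u|^2-|w|^2=1$ and $u\perp w$. It follows that
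\[
(x,s)\mapsto \exp(\ii I_x)s=\cosh|x|\,s+\ii\frac{\sinh|x|}{|x|}I_xs
\]
is a diffeomorphism from $\bR^7\times S^7$ onto $Q$. Hence $L$ is transitive. If $k\in K$ and $\exp(\ii I_x)ks=s$, then $x=0$. So the stabilizer of $s$ is contained in $K$.
\eproof

By Borel's theorem \cite{Borel} and Selberg's lemma, the linear semisimple group $L$ has a torsion-free cocompact lattice $\Gamma$. By Lemma \ref{transitive}, any such lattice acts freely, properly discontinuously and cocompactly on $Q$. The action is holomorphic, so $X=\Gamma\backslash Q$ is a compact complex manifold. As a smooth manifold, it is an $S^7$-bundle over the hyperbolic 7-manifold $\Gamma\backslash L/K$.

\subsection{A Construction of Hermitian Structures}

On $\lie{so}(8,\bC)$ consider the invariant bilinear form $(\xi,\eta)=-\frac12\tr\xi\eta$ and the norm $|\xi|^2=(\xi,\bar\xi)$. Let $\tau$ be the conjugation with fixed set $\lie l$. The indefinite Hermitian form $(\xi,\tau\eta)$ is invariant under $L$. We have $\tau\xi=\bar\xi$ on $\lie k\otimes\bC$ and $\tau\xi=-\bar\xi$ on $\lie m\otimes\bC$. Since $(I_a,I_a)=4$,
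\[
(\xi,\tau\xi)=|\xi|^2-\frac12\sum_a|(\xi,I_a)|^2.
\]
For $z\in Q$ and $v\in T^{1,0}_zQ=z^\perp$, take $\xi=vz^t-zv^t$. This assignment is $\SO(8,\bC)$-equivariant, and $(\xi,I_a)=\langle I_az,v\rangle$. Hence the Hermitian form
\begin{equation}\label{metric}
g_Q=2\sum_{0\leq p<q\leq7}|z_p\,dz_q-z_q\,dz_p|^2-\sum_{a=1}^7|\langle I_az,dz\rangle|^2
\end{equation}
on $Q$ is $L$-invariant. Here the $z_p$ are coordinates in any real orthonormal basis.

At a point $s\in S^7$ the first term of (\ref{metric}) is $2|v|^2$ and the second is $-|v|^2$. So $g_Q$ is positive definite at $s$, and by Lemma \ref{transitive} it is positive definite everywhere. It descends to $X$.

\subsection{The Chern Connection}

Let $g$ be any Hermitian metric. In holomorphic coordinates, its Chern connection $\nabla$ has coefficients $C_{ik}^m=g^{m\bar l}\partial_ig_{k\bar l}$. Its torsion is $T_{ik}^m=C_{ik}^m-C_{ki}^m$. Its curvature has type $(1,1)$, with $R_{i\bar jk}{}^m=-\partial_{\bar j}C_{ik}^m$ and
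\begin{equation}\label{curvature}
R_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}g_{k\bar l}+g^{p\bar q}\,\partial_ig_{k\bar q}\,\partial_{\bar j}g_{p\bar l}.
\end{equation}
For $(1,0)$-vectors write $A_xy=\frac12T(x,y)$. The metric is balanced if and only if $\tr A_x=0$ for all $x$. The second Bianchi identity reads
\begin{equation}\label{bianchi}
(\nabla_xR)(y,\bar u)-(\nabla_yR)(x,\bar u)+2R(A_xy,\bar u)=0.
\end{equation}

We say that $g$ has {\it skew curvature} if $R(v,\bar v)v=0$ for all $v$. By polarization, this means that $R_{i\bar jk\bar l}$ is skew-symmetric in $i,k$. By conjugation it is then skew-symmetric in $j,l$ as well.

Let $D=\nabla-A$ be the torsion-free connection with coefficients $\frac12(C_{ik}^m+C_{ki}^m)$. The curvature of $g$ is skew exactly when these coefficients are holomorphic. In that case
\begin{equation}\label{dbarA}
(\nabla_{\bar y}A)_x=-R(x,\bar y).
\end{equation}
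As $\nabla$ has no curvature of type $(2,0)$, the curvature of $D$ is then the holomorphic tensor
\begin{equation}\label{P}
P(x,y)=(\nabla_yA)_x-(\nabla_xA)_y-2A_{A_xy}+[A_x,A_y].
\end{equation}

\section{Curvature of $X=\Gamma\backslash Q$}

\subsection{The Complex Sphere}

By homogeneity, it suffices to compute at one point $s\in S^7$. Put $e_a=I_as$ and
\[
\phi_{abc}=\langle I_ae_b,e_c\rangle,\qquad 1\leq a,b,c\leq7.
\]
These real numbers are skew-symmetric in $b,c$ because $I_a$ is skew-symmetric. They are skew-symmetric in $a,b$ by (\ref{clifford}). Computing $\tr(I_i^tI_j)=8\delta_{ij}$ in the basis $s,e_1,\dots,e_7$, we get
\begin{equation}\label{six}
\sum_{b,c}\phi_{ibc}\phi_{jbc}=6\delta_{ij}.
\end{equation}
Define holomorphic coordinates $w_1,\dots,w_7$ near $s$ by
\[
z=z_0s+\sum_aw_ae_a,\qquad z_0=\Big(1-\sum_aw_a^2\Big)^{1/2}.
\]

\begin{proposition}\label{formula}
At $w=0$ the metric $g_Q$ satisfies $g_{k\bar l}=\delta_{kl}$, $T_{ik}^l=-2\phi_{ikl}$ and
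\begin{equation}\label{main}
R_{i\bar jk\bar l}=2\sum_a\phi_{aik}\phi_{ajl}-2(\delta_{ij}\delta_{kl}-\delta_{il}\delta_{kj}).
\end{equation}
\end{proposition}
\bproof
Consider the holomorphic 1-forms
\[
\theta_a=z_0\,dw_a-w_a\,dz_0,\qquad \beta_a=\sum_{i,k}\phi_{aik}w_i\,dw_k.
\]
Then $\langle I_az,dz\rangle=\theta_a+\beta_a$, and (\ref{metric}) becomes
\[
g_Q=2\sum_a|\theta_a|^2+2\sum_{a<b}|w_a\,dw_b-w_b\,dw_a|^2-\sum_a|\theta_a+\beta_a|^2 .
\]
The coefficients of $\theta_a-dw_a$ are holomorphic and vanish to second order at the origin. Therefore, summing over repeated indices,
\[
g_{k\bar l}=\delta_{kl}-\phi_{lik}w_i-\phi_{kjl}\bar w_j
+\big(2\delta_{ij}\delta_{kl}-2\delta_{il}\delta_{kj}-\phi_{aik}\phi_{ajl}\big)w_i\bar w_j+\cdots .
\]
The omitted terms are quadratic in $w$ alone, quadratic in $\bar w$ alone, or of order at least three. They do not contribute to (\ref{curvature}) at the origin.

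At the origin, $\partial_ig_{k\bar a}=-\phi_{aik}$ and $\partial_{\bar j}g_{a\bar l}=-\phi_{ajl}$. This gives the torsion, and shows that the last term in (\ref{curvature}) is $\phi_{aik}\phi_{ajl}$. Subtracting the coefficient of $w_i\bar w_j$, we obtain (\ref{main}).
\eproof

The right-hand side of (\ref{main}) is skew-symmetric in $i,k$. So $g_Q$ has skew curvature, and in particular $H=0$.

To see that $R\neq0$, note that the real skew-symmetric $7\times7$ matrices form a space of dimension 21. Choose a nonzero one, $\xi$, satisfying the seven linear equations $\sum_{i,k}\phi_{aik}\xi_{ik}=0$. Then
\[
\sum_{i,j,k,l}R_{i\bar jk\bar l}\,\xi_{ik}\,\xi_{jl}=-4\sum_{i,k}\xi_{ik}^2\neq0.
\]

The torsion is nonzero and trace-free, so the metric is balanced and not K\"ahler. By (\ref{six}), $\sum_kR_{i\bar jk\bar k}=12\delta_{ij}-12\delta_{ij}=0$. By the skew-symmetries, every other Ricci contraction agrees with this one up to sign. Theorem \ref{theorem1} is proved.

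\subsection{Products with Tori}

Let $E$ be a flat complex torus of dimension $n-7$. The product metric on $X\times E$ is balanced and has skew curvature. By Lemma \ref{transitive}, its universal cover is homotopy equivalent to $S^7$.

The universal cover of a compact Chern flat manifold is a complex Lie group \cite{Boothby}. A simply connected Lie group retracts onto a compact semisimple subgroup, so it is either contractible or has $\pi_3\neq0$. Neither is true of $S^7$. This proves Theorem \ref{theorem2}.

\section{Holonomy Theory}

From now on, $(M,g)$ is a compact connected balanced manifold with skew curvature. The word {\it parallel} refers to $\nabla$ unless another connection is named.

Taking the trace of (\ref{dbarA}), we get $\tr R(x,\bar y)=0$. Since $R_{i\bar jk\bar l}=R_{k\bar li\bar j}$, the mean curvature of the tangent bundle also vanishes:
\begin{equation}\label{mean}
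g^{i\bar j}R_{i\bar jk\bar l}=0.
\end{equation}
If $f$ is a holomorphic section of a Hermitian holomorphic bundle with zero mean curvature, then $g^{i\bar j}\partial_i\partial_{\bar j}|f|^2=|\nabla f|^2$. By the maximum principle, $f$ is parallel. This is Bochner's principle. In particular, {\it every holomorphic tensor on $M$ is parallel}.

\subsection{Splitting}

Let $\lie h$ be the holonomy algebra of $\nabla$ at a point. Decompose the holomorphic tangent space orthogonally as $V_0\oplus V_1\oplus\dots\oplus V_r$, where $\lie h$ acts trivially on $V_0$ and the other summands are irreducible and nontrivial. The summands extend to parallel subbundles on the universal cover $\widetilde M$.

In an adapted frame, $R_{i\bar jk\bar l}=0$ unless $k$ and $l$ belong to the same $V_\alpha$ with $\alpha\geq1$. By the two skew-symmetries, it vanishes unless all four indices belong to this $V_\alpha$. The Ambrose--Singer theorem then gives
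\[
\lie h=\lie h_1\oplus\dots\oplus\lie h_r,\qquad \lie h_\alpha\subset\lie{su}(V_\alpha).
\]
By Schur's lemma $\lie h_\alpha$ has no center. So it is semisimple, and the restricted holonomy group is compact. The modules $V_\alpha$ are pairwise inequivalent, so the deck transformations permute the corresponding subbundles. After passing to a finite cover, we may assume that each $V_\alpha$ is a parallel subbundle on $M$.

\begin{lemma}\label{splitting}
The manifold $\widetilde M$ is a Hermitian product $M_0\times\dots\times M_r$, with $M_\alpha$ tangent to $V_\alpha$. The factor $M_0$ is a complex Lie group with a left-invariant metric.
\end{lemma}
\bproof
Consider a component $V_\alpha\otimes V_\beta\to V_\gamma$ of $A$ whose three indices are not all equal. By (\ref{dbarA}) it is holomorphic. It is therefore parallel, and hence $\lie h$-invariant. So it vanishes if some nonzero index occurs exactly once. Up to skew-symmetry, two cases remain, with $\alpha\geq1$.

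The first is $V_\alpha\otimes V_\alpha\to V_0$. If this component is nonzero, then $V_\alpha$ carries a parallel symplectic form $\epsilon$ on $\widetilde M$. The expression $\epsilon(R(x,\bar u)y,z)$ is symmetric in $y,z$ and skew-symmetric in $x,y$, so it vanishes. Then $\lie h_\alpha=0$, a contradiction.

The second is $V_0\otimes V_\alpha\to V_\alpha$. By Schur's lemma, $A_xy=\lambda(x)y$ for $x\in V_0$ and $y\in V_\alpha$, where $\lambda$ is a parallel 1-form. Let $R_\alpha$ be the part of $R$ on $V_\alpha$. Equation (\ref{bianchi}) and its conjugate give
\[
\nabla_xR_\alpha=-2\lambda(x)R_\alpha,\qquad \nabla_{\bar x}R_\alpha=-2\overline{\lambda(x)}R_\alpha .
\]
Thus $x|R_\alpha|^2=-4\lambda(x)|R_\alpha|^2$. At a maximum of $|R_\alpha|^2$ on $M$ this forces $\lambda=0$. Being parallel, $\lambda$ vanishes everywhere.

So the torsion is the direct sum of its restrictions to the $V_\alpha$. The Levi-Civita connection differs from $\nabla$ by a linear combination of permutations of the tensor $g(T(\cdot,\cdot),\cdot)$. It therefore preserves each summand, and de Rham's theorem gives a Riemannian product. For the same reason, the complex structure on each summand is Levi-Civita parallel along the other summands. So the product is holomorphic.

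Finally, $M_0$ is flat, and its torsion is holomorphic and hence parallel. A parallel unitary frame on $M_0$ consists of complete holomorphic vector fields with constant structure functions. As $M_0$ is simply connected, it is a complex Lie group on which this frame is left-invariant.
\eproof

Fix $\alpha\geq1$ and write $Y=M_\alpha$, $V=V_\alpha$, $m=\dim V$ and $\lie g=\lie h_\alpha\otimes\bC$. The symbols $g,A,D,P,R$ now refer to $Y$. The group $\pi=\pi_1(M)$ acts on $Y$ by holomorphic isometries. A $\pi$-invariant holomorphic tensor on $Y$ defines one on $M$, so it is parallel. In particular, $P$ is parallel.

\subsection{An Invariant Quadratic Form}

\begin{lemma}\label{notflat}
The connection $D$ on $Y$ is not flat.
\end{lemma}
\bproof
Suppose that $P=0$. Then there is a developing map $Y\to\bC^m$, equivariant for an affine action of $\pi$. In affine coordinates $C_{ik}^l=A_{ik}^l$, so $\partial_ig_{k\bar l}$ is skew-symmetric in $i,k$. The expression $\partial_j\partial_ig_{k\bar l}$ is also symmetric in $j,i$, so it vanishes. By conjugation, the antiholomorphic second derivatives vanish too. Hence $g$ is the pull-back of a polynomial Hermitian matrix $\hat g$ on $\bC^m$.

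Since $\partial_i\log\det g=\tr A_i=0$, the determinant of $\hat g$ is a positive constant. So $\hat g$ is positive definite on all of $\bC^m$, and its inverse is polynomial. It is also $\pi$-invariant.

Let $z\mapsto Bz+b$ be the action of an element of $\pi$. After moving the origin, we may assume that $b$ lies in the generalized eigenspace of $B$ for the eigenvalue 1. The orbit $z_k$, $k\in{\bf Z}$, of the origin then grows at most polynomially. The length of $B^kv$ for $\hat g(z_k)$ equals the length of $v$ for $\hat g(0)$. Therefore $\|B^k\|$ grows at most polynomially as $k\to\pm\infty$. So all eigenvalues of $B$ have modulus one, and the linear holonomy group of $D$ has bounded traces.

This group is irreducible. Indeed, an invariant subspace defines a flat holomorphic subbundle $F$ of $V\to M$. Its first Chern form for the induced metric is exact. As $M$ is balanced, the integral of this form against $\omega^{n-1}$ is zero. By the Gauss equation and (\ref{mean}), the same integral is a negative multiple of the squared $L^2$-norm of the second fundamental form of $F$. So $F$ is parallel, and $F=0$ or $F=V$.

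By Burnside's theorem, an irreducible linear group spans the full matrix algebra. If its traces are bounded, it is therefore bounded and preserves a Hermitian product. We obtain a flat Hermitian metric $g'$ on the holomorphic bundle $V\to M$. By Bochner's principle, the identity map from $(V,g')$ to $(V,g)$ is parallel. Hence $R=0$ on $V$, a contradiction.
\eproof

Regard $\lie g$ as a parallel subbundle of ${\rm End}\,V$. Write $A=A'+A''$, where $A'_x\in\lie g$ and $A''_x\perp\lie g$. Since $R(x,\bar y)\in\lie g$, equation (\ref{dbarA}) shows that $A''$ is holomorphic. It is therefore parallel.

\begin{lemma}\label{quadratic}
There is a nondegenerate $\lie g$-invariant symmetric bilinear form on $V$.
\end{lemma}
\bproof
Suppose not. As $V$ is irreducible, every invariant symmetric form on it is then zero. In particular, $V$ is not isomorphic to a simple ideal of $\lie g$. So there is no nonzero equivariant map from $V$ to $\lie g\cong\lie g^*$.

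The connection $D'=D+A''=\nabla-A'$ is holomorphic. Since $A'$ takes values in $\lie g$, every parallel tensor is $D'$-parallel, and the curvature $P'$ of $D'$ takes values in $\lie g$. Both $P'$ and the torsion $T'$ of $D'$ are holomorphic and $\pi$-invariant. So they are $\lie g$-invariant and $D'$-parallel.

Following Nomizu \cite{Nomizu}, extend the bracket of $\lie g$ to $\lie s=\lie g\oplus V$ by
\[
[\xi,x]=\xi x,\qquad [x,y]=-P'(x,y)-T'(x,y).
\]
The Jacobi identity follows from invariance and the two Bianchi identities of $D'$. By the first paragraph, the Killing form of $\lie s$ vanishes on $V\times V$ and on $V\times\lie g$. Its kernel is a solvable ideal, which meets the semisimple algebra $\lie g$ trivially. So $V$ is this solvable ideal. Then $[V,V]$ is a proper submodule of $V$, and hence zero. Thus $P'=0$ and $T'=0$.

The equation $T'=0$ says that $A''_xy=A''_yx$. Since $A$ is skew-symmetric,
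\[
A'_xy+A'_yx=-2A''_xy.
\]
Average this identity over the restricted holonomy group. The right-hand side is unchanged. The average of $A'$ is an equivariant map $V\to\lie g$, so it is zero. Hence $A''=0$, and $D=D'$ is flat. This contradicts Lemma \ref{notflat}.
\eproof

Extend the form in Lemma \ref{quadratic} to a parallel tensor $q$ on $Y$. Define an antilinear map $\sigma_1$ by $g(x,\bar y)=q(x,\sigma_1y)$. By Schur's lemma $\sigma_1^2$ is a scalar. It is positive because $|\sigma_1y|^2=\sigma_1^2|y|^2$. Hence
\begin{equation}\label{sigma}
g(x,\bar y)=\mu\, q(x,\sigma y)
\end{equation}
for a constant $\mu>0$ and a parallel antilinear involution $\sigma$. Its fixed set $V_{\bR}$ is a Euclidean space for $q$, and $\lie h_\alpha$ is an irreducible subalgebra of $\lie{so}(V_{\bR})$. We call a form {\it real} if it is real-valued on $V_{\bR}$.

\subsection{Cross Products}

We use the following part of the skew-torsion holonomy theorem \cite{OR} \cite{Nagy}. {\it Let $\lie a$ be a proper irreducible subalgebra of $\lie{so}(m,\bR)$. Then the 3-forms $\Theta$ on $\bR^m$ with $\iota_x\Theta\in\lie a$ for all $x$ form a space of dimension at most one.}

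\begin{lemma}\label{cross}
We have $m=7$, and $\varphi(x,y,z)=q(A_xy,z)$ is a 3-form. After multiplying $q$ by a constant,
\begin{eqnarray}
A_v^2w&=&q(v,w)v-q(v,v)w,\label{square}\\
2(\nabla_xA)_yz&=&[A_x,A_y]z-2A_{A_xy}z-q(y,z)x+q(x,z)y.\label{nablaA}
\end{eqnarray}
\end{lemma}
\bproof
Define a complex multilinear form by
\begin{equation}\label{Psi}
\Psi(x,y,z,w)=q\big(R(x,\overline{\sigma y})z,w\big).
\end{equation}
It is skew-symmetric in each of the pairs $(x,z)$, $(y,w)$ and $(z,w)$, so it is a 4-form. It is real because $\overline{R_{i\bar jk\bar l}}=R_{j\bar il\bar k}$.

Take a point where $\Psi\neq0$. The contractions $\iota_y\Psi$, $y\in V_{\bR}$, span a space of dimension at least four. Each of them is a 3-form whose own contractions lie in $\lie h_\alpha$. By the theorem just quoted, $\lie h_\alpha=\lie{so}(V_{\bR})$, with $m\geq4$.

For $m\geq4$ there are no nonzero $\SO(m)$-invariant tensors of degree three. So $A''=0$, and every $A_x$ is skew-adjoint for $q$. Thus $\varphi$ is a 3-form and $Dq=0$. It follows that $P$ is an $\SO(m)$-invariant algebraic curvature tensor for $q$:
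\[
P(x,y)z=\kappa\big(q(y,z)x-q(x,z)y\big).
\]
The constant $\kappa$ is nonzero by Lemma \ref{notflat}. Replacing $q$ by $\kappa q$, and redefining $\sigma$, $\mu$ and $\Psi$ accordingly, we arrange that $\kappa=1$.

Equation (\ref{P}) and the skew-symmetry of $A$ give
\[
q(v,v)w-q(v,w)v=P(w,v)v=-(\nabla_vA)_vw-A_v^2w .
\]
As operators on $w$, the left-hand side and $A_v^2$ are self-adjoint for $q$, while $(\nabla_vA)_v$ is skew-adjoint. This proves (\ref{square}) and shows that $(\nabla_vA)_v=0$. Polarizing the last identity and substituting in (\ref{P}), we obtain (\ref{nablaA}).

By (\ref{square}), $q(A_vw,A_vw)=q(v,v)q(w,w)-q(v,w)^2$. So $A$ is a vector cross product for the nondegenerate form $q$. By Hurwitz's theorem such products exist only in dimensions $1$, $3$ and $7$ (see \cite{BrownGray}). Hence $m=7$.
\eproof

\section{Uniqueness of the Non-flat Factor}

It remains to identify the Hermitian metric on $Y$. Multiplying $g$ by a constant does not change $\nabla$, so we may assume that $\mu=1$ in (\ref{sigma}).

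We recall some facts about cross products in dimension seven \cite{BrownGray} \cite{Bryant}. On a Euclidean space they form one orbit of ${\rm O}(7)$, and on its complexification they form one orbit of ${\rm O}(7,\bC)$. Let $\varphi$ be the 3-form of such a product and let $\psi=*\varphi$. Then $q(\varphi,\varphi)=7$, and $u\mapsto\iota_u\psi$ is an isomorphism from $V$ onto the tangent space of the orbit at $\varphi$. For generic $y$, the equation $\iota_y\iota_u\psi=0$ implies that $u$ is a multiple of $y$.

\begin{lemma}\label{real}
The form $\varphi$ is real at every point where $R\neq0$.
\end{lemma}
\bproof
By (\ref{dbarA}) and (\ref{Psi}), $\nabla_{\overline{\sigma y}}\,\varphi=\iota_y\Psi$. Since $q$ is parallel and $\varphi$ defines a cross product at every point, each covariant derivative of $\varphi$ is tangent to the complex orbit. So there is a linear map $N$ with
\[
\iota_y\Psi=\iota_{Ny}\psi .
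\]
Contracting with $y$, we find that $Ny$ is a multiple of $y$ for generic $y$. Hence $N$ is a scalar $\lambda$, and $\Psi=\lambda\psi$.

Where $R\neq0$ we have $\lambda\neq0$. As $\Psi$ is real, so is $\lambda\varphi=*\Psi$. Therefore $7\lambda^2=q(\lambda\varphi,\lambda\varphi)>0$. So $\lambda$ is real, and so is $\varphi$.
\eproof

\begin{proposition}\label{unique}
The factor $(Y,g)$ is holomorphically isometric to $(Q,cg_Q)$ for some $c>0$.
\end{proposition}
\bproof
Work on the nonempty open set where $R\neq0$, in orthonormal frames of $V_{\bR}$. These frames are unitary for $g$. By (\ref{nablaA}), the components of the $(1,0)$-derivative of $\varphi$ are universal polynomials in the components of $\varphi$. By Lemma \ref{real}, the components of its $(0,1)$-derivative are their complex conjugates.

Using (\ref{dbarA}) and induction, we see that the components of all the tensors $\nabla^kT$ and $\nabla^kR$, $k\geq0$, are universal polynomials in the components of $\varphi$. At a given point we may choose the frame so that $\varphi$ has its standard components.

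Now let $Y$ and $Y'$ be two non-flat factors, normalized as above and possibly coming from different compact manifolds. We have found a unitary map between a tangent space of $Y$ and a tangent space of $Y'$ which matches all the tensors $\nabla^kT$ and $\nabla^kR$.

The metrics are real analytic, since (\ref{mean}) is an elliptic system with analytic coefficients. The Chern connections are geodesically complete, since they preserve complete metrics. On simply connected manifolds with complete analytic connections, a linear isomorphism matching all these tensors extends to a global affine isomorphism \cite[Chapter VI, Section 7]{KN}. This isomorphism preserves the metrics and the complex structures, because they are parallel. So $Y$ and $Y'$ are holomorphically isometric.

Finally, apply Lemmas \ref{splitting} and \ref{cross} to the manifold $X$ of Theorem \ref{theorem1}. It is not Chern flat and has dimension seven. So $(Q,g_Q)$ is itself a non-flat factor, and we may take $Y'$ to be a constant rescaling of it.
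\eproof

Lemma \ref{splitting} and Proposition \ref{unique} together prove Theorem \ref{theorem3}.

\begin{remark}
With three quaternionic units in place of $I_1,\dots,I_7$, formula (\ref{metric}) defines a metric on the complex three-sphere ${\rm SL}(2,\bC)$. The two terms in (\ref{main}) then cancel, and one recovers a classical Chern flat example. In dimension seven their difference is a multiple of the associator of the octonions. So the curvature of $g_Q$ measures the failure of associativity, and $H$ vanishes because the associator is alternating.
\end{remark}

\begin{remark}
Our results do not decide the case $c\neq0$ of the conjecture. Nor do they decide the case $c=0$ in dimensions three to six, except under the hypotheses of Theorem \ref{theorem3}. The mechanism used here has no direct analogue for $c\neq0$. If $R(v,\bar v)v=c|v|^2v$, then the part of $R_{i\bar jk\bar l}$ symmetric in $j,l$ is the parallel tensor $\frac c2(g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j})$. Symmetrizing (\ref{bianchi}) in the barred indices and taking a trace gives $cT=0$, so the metric is K\"ahler.
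\end{remark}

\end{document}
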